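\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hM}{\widehat M}
\newcommand{\hZ}{\widehat Z}
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[$L^2$ cohomology of quasi-fibered boundary metrics]
{$L^2$ cohomology, parabolicity and quasi-fibered boundary metrics}
\author{Claude}
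\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasi-fibered boundary metric, of any depth, has finite dimensional spaces of $L^2$ harmonic forms, and we express these spaces in terms of the topology of the stratified compactification. The intersection cohomology formula of T.~Hausel, E.~Hunsicker and R.~Mazzeo remains true in depth two and fails in depth three. In general it has to be corrected by a logarithmic filtration, which is cut by a parabolicity condition. As an application we compute the $L^2$ harmonic forms of all crepant QALE resolutions.
\end{abstract}
\maketitle

\section{Introduction}

For a complete Riemannian manifold $(M,g)$, put
$$\cH^k(M)=\{\alpha\in L^2(\Lambda^kT^*M),\ d\alpha=0,\ d^*\alpha=0\}.$$
If $M$ is closed, this is the real cohomology of $M$. If $M$ is open, one faces the two problems from which G.~Carron starts in \cite{C1}:
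\begin{itemize}
\item[i)] to decide whether $\cH^k(M)$ has finite dimension;
\item[ii)] to compute it from topological data.
\end{itemize}
Both are solved for cylindrical ends \cite{APS}, corners of codimension two \cite{Mu}, flat ends \cite{C2} and fibered boundary metrics \cite{HHM}. It is shown in \cite{C1} that several of these answers have a common cause, the parabolicity of the ends.

Many natural metrics have an iterated structure: at infinity they look like the product of a cone with a manifold which is again non compact and of the same kind. These are the \emph{quasi-fibered boundary} (QFB) metrics of R.~Conlon, A.~Degeratu and F.~Rochon \cite{CDR}, and the number of iterations is the \emph{depth}. They include the fibered boundary metrics (depth one), the QALE metrics of D.~Joyce \cite{J}, the quasi-asymptotically conical metrics of \cite{DM} and, according to the announcement \cite{FKS}, the metrics of monopole moduli spaces.

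Beyond depth one, the known results require further hypotheses. G.~Carron treated QALE spaces of depth two \cite{C3}. C.~Kottke and F.~Rochon \cite{KR1,KR2} obtain finiteness when certain Hodge--de Rham operators on the strata and their links have no kernel in a range of degrees. They compute $\cH^k$ for several families, among them the Hilbert schemes of points of $\C^2$. To our knowledge even problem i) was open for general QFB metrics. We solve both problems without any hypothesis.

A QFB manifold has a stratified compactification $\hM$ and a radial function $r=e^t$. In Section~\ref{sec2} we attach to each weight $w(t)$ a constructible complex of sheaves $\cI_w$ on $\hM$. It depends only on $w$ and on the stratified space $\hM$. As $w$ increases, $H^k(\hM,\cI_w)$ passes from $H^k_c(M)$ to $H^k(M)$ in finitely many steps.

\begin{theo}\label{A}
Let $(M,g)$ be a QFB manifold. For every $k$ the space $\cH^k(M)$ has finite dimension, and
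$$\cH^k(M)\simeq\ima\big[H^k(\hM,\cI_{w_-})\longrightarrow H^k(\hM,\cI_{w_+})\big],$$
where $w_-$ and $w_+$ are any sufficiently large weights subject to
$$\int^\infty e^{-2kt}w_-(t)\,dt<\infty,\qquad \int^\infty\frac{dt}{e^{-2kt}w_+(t)}=\infty .$$
\end{theo}

The condition on $w_+$ is the parabolicity condition of \cite{C1}. The complexes $\cI_{w_\pm}$ lie between two intersection complexes. For a stratum $S$ of $\hM\setminus M$, put
$$p_-(S)=k-1-\lceil\tfrac12\dim S\rceil,\qquad p_+(S)=k-1-\lfloor\tfrac12\dim S\rfloor .$$
Write $IH^*_p(\hM)$ for the hypercohomology of Deligne's complex \cite{GM} in which the local cohomology along $S$ is kept in degrees $\le p(S)$.

\begin{theo}\label{B}
If $\hM\setminus M$ contains no chain of three odd dimensional strata, each in the closure of the next, then
$$\cH^k(M)\simeq\ima\big[IH^k_{p_-}(\hM)\longrightarrow IH^k_{p_+}(\hM)\big].$$
In particular this holds in depth at most two. There is a QFB manifold of dimension six and depth three for which $\cH^3(M)$ is strictly larger than this image.
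\end{theo}

In depth one, this formula is the theorem of \cite{HHM}. For QALE spaces of arbitrary depth, Theorem~\ref{A} takes a simple form.

\begin{coro}\label{Cq}
Let $\Gamma\subset SU(n)$ be finite, and let $\pi:M\to\C^n/\Gamma$ be an algebraic crepant resolution with a QALE metric. Then
$$\cH^k(M)\simeq\{c\in H^k(M),\ c|_{\pi^{-1}(x)}=0\text{ for all }x\ne0\}.$$
\end{coro}

This contains the case of Hilbert schemes, proved in \cite{KR1}.

We use no parametrix. By induction on the depth, we show that the de Rham complex of $M$ is equivalent, with uniform bounds, to a finite sum of weighted complexes on a half-line. The comparison of weighted forms with sheaves on $\hM$ comes from \cite{HHM,KR1}. Truncating along a subspace in one critical degree is the idea behind the mezzoperversities of \cite{ABLMP}, and logarithmic filtrations entered $L^2$ theory with S.~Zucker \cite{Zu}. The cut-off arguments are those of \cite{JZ,C1}.

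\section{$L^2$ cohomology and intersection cohomology}\label{sec2}

This section defines the complexes $\cI_w$. Recall first that $\cH^k(M)$ is isomorphic to the reduced $L^2$ cohomology, that is, to the quotient of the closed $L^2$ forms by the closure of $dC_0^\infty$. It therefore depends only on the quasi-isometry class of $g$.

\subsection{The geometry at infinity}
A QFB metric lives on the interior $M$ of a compact manifold with fibered corners. We refer to \cite{CDR} and \cite[\S1]{KR1} for the definition, and use only the following facts. A closed manifold has depth zero and $r=1$.

\begin{itemize}
\item Collapsing the boundary fibers gives a compact stratified space $\hM\supset M$. The set $\partial\hM=\hM\setminus M$ is a finite union of connected strata $S$. We put $n_S=\dim S+1$.
\item The inverse $r=e^t\ge1$ of a total boundary defining function is proper, has bounded gradient, and has no critical point outside a compact set.
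\item Let $y\in S$ and $n=n_S$. There are a QFB manifold $Z$ of smaller depth (the fiber), a small ball $B\subset\mathbb S^{n-1}$, a number $\delta>0$ and a neighborhood $\mathcal N$ of $y$ such that
\begin{equation}\label{chart}
\mathcal N\cap M=\{(x,z)\in\R^n\times Z,\ x/|x|\in B,\ r_Z(z)<\delta|x|\}.
\end{equation}
On this set $r=|x|$, and $g$ is quasi-isometric to $|dx|^2+g_Z$. The coordinates $(x/|x|,\,r_Z/|x|,\,z)$ identify the stratified space $\mathcal N$ with the product of $B$ and the open cone over $\hZ$.
\end{itemize}
Thus $\mathcal N\setminus S=B\times\,]0,\delta[\,\times\hZ$, and we denote by $\pr$ its projection to $\hZ$.

\subsection{Weights}
A Hardy field is a field of germs of real functions at $t=+\infty$ which is closed under derivation. We fix a maximal one, $\mathbf H$. By a theorem of M.~Singer \cite[Theorem 2]{R}, $\mathbf H$ contains every germ $q$ which solves an equation $q'=P(q)$ with $P\in\mathbf H[X]$.

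A \emph{weight} is a positive $w\in\mathbf H$ with $\log w=O(t)$, extended to a positive continuous function on $[0,\infty[$. Then $w'/w$ has a finite limit, which we write $2\omega(w)$. We write $w\lesssim w'$ for $w=O(w')$, $w\prec w'$ for $w=o(w')$, and $w\asymp w'$ when $w\lesssim w'\lesssim w$. Since every element of $\mathbf H$ has a limit in $[-\infty,\infty]$, the weights are totally ordered modulo $\asymp$. We add a least element $0$ and a greatest element $\infty$, with $\omega(0)=-\infty$, $\omega(\infty)=+\infty$ and $1/\infty=0$.

Let $u\prec v$ and let $j$ be an integer. Put $U=e^{-2jt}u$ and $V=e^{-2jt}v$, and define
\begin{equation}\label{riccati}
Q_j(u,v)=e^{2jt}q,\qquad\text{where}\quad q'=U-q^2/V,\quad q(0)=1 .
\end{equation}
The function $q$ is positive, is defined for all $t\ge0$, and belongs to $\mathbf H$. For any $\psi$ we have $(q\psi^2)'\le U\psi^2+V\psi'^2$, with equality when $\psi'=q\psi/V$. Hence
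\begin{equation}\label{var}
q(T)=\min\Big\{\psi(0)^2+\int_0^T(U\psi^2+V\psi'^2)\,dt,\ \ \psi(T)=1\Big\},
\end{equation}
where $\psi$ is constant if $v=\infty$. So $Q_j$ is nondecreasing in $u$ and in $v$, it is well defined modulo $\asymp$, and
\begin{equation}\label{bounds}
\Big(1+\int_0^T\frac{dt}V\Big)^{-1}\le q(T)\le1+\int_0^TU\,dt .
\end{equation}

\begin{lem}\label{Q}
The function $Q=Q_j(u,v)$ is a weight, and $u\lesssim Q\lesssim v$. If $\omega(u)>j$ then $Q\asymp u$. If $\omega(v)<j$ then $Q\asymp v$. In all other cases $\omega(Q)=j$.
\end{lem}
\proof
By \eqref{bounds}, $Q$ is a weight. We have $U\lesssim V$. Testing \eqref{var} with a function supported in $[T-1,T]$ gives $q\lesssim V$. The inequality $\psi(T)^2\le2\int_{T-1}^T(\psi^2+\psi'^2)$ gives $U\lesssim q$. The three remaining assertions now follow from \eqref{bounds}.
\endproof

We also need the discrete form of \eqref{var}. For a sequence $x$, put $\Delta x_m=x_{m+1}-x_m$ and
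$$E_N(x)=x_0^2+\sum_{m=1}^NU(m)x_m^2+\sum_{m=0}^{N-1}V(m)(\Delta x_m)^2 .$$
Linear interpolation in one direction, and the trace inequality just used in the other, give
\begin{equation}\label{discrete}
\min\{E_N(x),\ x_N=1\}\asymp q(N).
\end{equation}

A \emph{system} is a family of finite dimensional vector spaces $F_w$, for $0\lesssim w\lesssim\infty$, with compatible maps $F_w\to F_{w'}$ for $w\lesssim w'$. We require a finite set of weights, the \emph{jumps}, such that this map is bijective when $]w,w']$ contains no jump. As for any finite sequence of linear maps (see \cite{ZC}), a system is a direct sum of \emph{bars} $[u,v[$. Such a bar is a line which is present for $u\lesssim w\prec v$, or for all $w\gtrsim u$ when $v=\infty$. We define a subsystem by
$$F^{(j)}=\bigoplus\,[Q_j(u,v),v[\ \ \subset\ \ F=\bigoplus\,[u,v[\ .$$
It does not depend on the decomposition. Indeed, by monotonicity, $F^{(j)}_w$ is the sum of the images in $F_w$ of the spaces $\ker(F_u\to F_v)$, taken over all $u\prec v$ with $Q_j(u,v)\lesssim w$; for $v=\infty$ this kernel is to be read as $F_u$. By Lemma~\ref{Q},
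\begin{equation}\label{trunc}
F^{(j)}_w=F_w\ \text{ if } j<\omega(w),\qquad F^{(j)}_w=0\ \text{ if } j>\omega(w).
\end{equation}

\subsection{The complexes $\cI_w$}
On $M$ we put $\cI_w=\R$. We then add the strata one at a time, by decreasing dimension. Suppose $\cI_w$ is defined on an open set $X$, let $S$ be the next stratum, and let $i:X\to X\cup S$ be the inclusion. Put
$$w^Z=e^{-n_St}w,\qquad A=\lfloor\omega(w^Z)\rfloor,\qquad F^j_{w^Z}=(R^ji_*\cI_w)_y\quad(y\in S).$$
Represent $Ri_*\cI_w$ by means of the Godement resolution. We define $\cI_w$ on $X\cup S$ as the subcomplex of sections whose germs along $S$ vanish in degrees $>A$ and, in degree $A$, are closed with class in $(F^A)^{(A)}_{w^Z}$. By \eqref{trunc},
\begin{equation}\label{stalk}
H^j(\cI_w)_y=(F^j)^{(j)}_{w^Z}\qquad\text{for all } j .
\end{equation}

This makes sense by induction on the depth. The construction is local and commutes with taking the product with a manifold, up to the shift of the weight. Hence
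$$\cI_w|_{\mathcal N\setminus S}\simeq\pr^{-1}\cI^Z_{w^Z},\qquad F^j_{w^Z}=H^j(\hZ,\cI^Z_{w^Z}),$$
where $\cI^Z$ denotes the complexes attached to $\hZ$. So $F^j$ is a system, and it is locally constant along $S$ together with its canonical subsystem. It follows that $\cI_w$ is constructible. The natural maps $\cI_w\to\cI_{w'}$ are quasi-isomorphisms unless $]w,w']$ contains one of the finitely many weights
\begin{equation}\label{jumps}
e^{n_St}Q_j(u,v),\quad e^{n_St}v,\qquad [u,v[\text{ a bar of }F^j .
\end{equation}
Therefore $H^j(\hM,\cI_w)$ is again a system; we call its bars the \emph{bars of $M$ of degree $j$}. For $w=0$ it equals $H^j_c(M)$, and for $w=\infty$ it equals $H^j(M)$.

By Lemma~\ref{Q} and induction, every jump has $\omega\in\frac12\Z$. If $2a\notin\Z$, then \eqref{trunc} shows that $\cI_{e^{2at}}$ is Deligne's complex for the perversity $p(S)=\lfloor a-n_S/2\rfloor$. In particular
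\begin{equation}\label{IH}
IH^k_{p_\pm}(\hM)=H^k(\hM,\cI_{e^{2(k\pm1/4)t}}).
\end{equation}

\section{$L^2$ cohomology and parabolicity}

\subsection{A model on the half-line}
We measure a form $\alpha$ of degree $p$ on a set $Y\subset M$ by the rescaled norm
$$\|\alpha\|^2_Y=\int_Yr^{2p}|\alpha|^2 .$$
Let $\Omega(Y)$, respectively $\Omega_{loc}(Y)$, be the complex of forms such that $\alpha$ and $d\alpha$ are in $L^2(Y)$, respectively $L^2_{loc}(Y)$.

Let $\cA_w$ be the complex of sheaves on $\hM$ whose sections over an open set $O$ are the $\alpha\in\Omega_{loc}(O\cap M)$ with the following property: each point of $O\cap\partial\hM$ has a neighborhood $O'$ such that
$$\|\alpha\|^2_{O'\cap\{m<t<m+2\}}+\|d\alpha\|^2_{O'\cap\{m<t<m+2\}}=O(w(m))\qquad(m\to\infty).$$
For $w=\infty$ there is no condition. In the charts \eqref{chart}, cut-off functions $\varphi$ of $x/|x|$ and $r_Z/|x|$ satisfy $|d\varphi|=O(1/r)$. So $\cA_w$ is fine. Near a point of $\partial \hM\cap\mathcal N\setminus S$ we have $r_Z\asymp|x|$. Hence the pull-back of forms defines a morphism $\pr^{-1}\cA^Z_{w^Z}\to\cA_w$ on $\mathcal N\setminus S$.

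To a bar $b=[u,v[$ of degree $j$ we attach a complex $K_b$ of sequences indexed by $m\ge0$. It consists of sequences $c$ in degree $j-1$, pairs $(a,c')$ in degree $j$, and sequences $a'$ in degree $j+1$, with
$$dc=(c,\Delta c),\qquad d(a,c')=\Delta a-c' .$$
If $v=\infty$ we omit $c$ and $c'$. If $u=0$ we omit $a'$ and the $a_m$ with $m\ge1$. At the site $m$, the squared norms are $u(m)a_m^2$, $u(m)a_m'^2$, $v(m)c_m^2$ and $v(m)c_m'^2$, except that $a_0$ has norm $|a_0|$. In all cases the closed elements of degree $j$ are the
$$\langle x\rangle=(x,\Delta x),$$
where $x$ is a uniquely determined sequence, which is constant if $v=\infty$.

Fix a large integer $t_0$, and put $Y_0=\{t<t_0+2\}$ and $Y_m=\{t_0+m<t<t_0+m+2\}$ for $m\ge1$. The component of a form at the site $m$ is its restriction to $Y_m$. A linear map is \emph{controlled} if the component of the image at $m$ depends only on the components at a bounded distance from $m$, and is bounded by their norms uniformly in $m$. A homotopy equivalence is controlled if the map, a homotopy inverse and the two homotopies are controlled.

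\begin{prop}\label{model}
Let $M$ be a QFB manifold.
\begin{itemize}
\item[(a)] Over any open subset of $\hM$ there is exactly one morphism $\iota_w:\cI_w\to\cA_w$ of the derived category which extends the de Rham morphism $\R\to\cA_w|_M$. These morphisms commute with the maps induced by $w\lesssim w'$.
\item[(b)] For each bar $b=[u,v[$ of $M$ there is a closed form $f_b\in\cA_u(\hM)$ which represents the image of its generator by $\iota_u$. There is a controlled homotopy equivalence $\bigoplus_bK_b\to\Omega_{loc}(M)$ which sends $\langle1\rangle\in K_b$ to $f_b$.
\end{itemize}
\end{prop}

In depth zero this is Hodge theory. In the next two subsections we assume the proposition for all fibers $Z$ of $M$, and prove it for $M$.

\subsection{A local computation}
We begin with two Hardy inequalities.

\begin{lem}\label{hardy}
Let $P$ be a weight. The following hold with constants independent of $N$.
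\begin{itemize}
\item[(a)] Every sequence $x$ satisfies
$$\sum_{m\le N}e^{-2(N-m)}P(m)x_m^2\lesssim x_0^2+P(N)x_N^2+\sum_{m<N}P(m)(\Delta x_m)^2 .$$
\item[(b)] Every sequence $a'$ can be written $a'=\Delta a$ with
$$\sum_{m\le N}P(m)a_m^2\lesssim\sum_{m<N}e^{2(N-m)}P(m)a_m'^2 .$$
\end{itemize}
\end{lem}
\proof
(a) Let $D$ be the last sum. Suppose $\omega(P)>-1$. There is $\theta\in\,]0,1[$ such that $P(m)\lesssim e^{2\theta(l-m)}P(l)$ for $l\ge m$. Since $x_m^2\le2x_N^2+2D\sum_{m\le l<N}P(l)^{-1}$, we get
$$P(m)x_m^2\lesssim e^{2\theta(N-m)}\big(P(N)x_N^2+D\big).$$
Suppose instead $\omega(P)\le-1$. Then $P$ is bounded and $\sum_{l<m}P(l)^{-1}\lesssim P(m)^{-1}$, so $P(m)x_m^2\lesssim x_0^2+D$. In both cases it remains to sum over $m$.

(b) Normalize the right-hand side to $1$. If $\omega(P)>0$, take $a_N=0$. By the Cauchy--Schwarz inequality, the left-hand side is at most
$$\sum_{l<N}e^{-2(N-l)}\sum_{m\le l}\frac{P(m)}{P(l)}\lesssim1 .$$
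If $\omega(P)\le0$, take $a_0=0$. We get the same expression with the inner sum taken over $l<m\le N$, and that sum is $O(e^{N-l})$.
\endproof

Fix $y\in S$, a weight $w$ and a bounded open interval $I$. Consider sequences $(\alpha_T)_{T\in\mathbb N}$, where $\alpha_T\in\Omega(\mathcal N\cap\{t\in T+I\})$. We define two complexes of germs of such sequences, as $\mathcal N$ shrinks to $y$:
\begin{itemize}
\item $L^I_w$ consists of those with $\|\alpha_T\|^2+\|d\alpha_T\|^2=O(w(T))$;
\item $\widetilde L^I_w$ consists of those which satisfy this bound on $\{r_Z>\delta'|x|\}$, for each $\delta'>0$.
\end{itemize}
For a weight $\rho$, let $\cO(\rho)$ be the space of germs at infinity of real sequences $\lambda$ with $\lambda_T^2\rho(T)=O(1)$. We let $\cO(0)$ be the space of all germs, and $\cO(\infty)=0$. When $y$ and $w$ are fixed we abbreviate $\cO_u=\cO(u/w^Z)$.

\begin{lem}\label{local}
The maps $\lambda\mapsto(\lambda_T\pr^*f_b)_T$ induce an isomorphism
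$$\bigoplus_{b=[u,v[}\cO_u/\cO_v\ \simeq\ H^j(\widetilde L^I_w),$$
where $b$ runs over the bars of $Z$ of degree $j$. The map $H^j(L^I_w)\to H^j(\widetilde L^I_w)$ is injective, and its image is $\bigoplus_b\cO_{Q_j(u,v)}/\cO_v$.
\end{lem}
\proof
Since $\delta$ tends to $0$, we may replace $\mathcal N\cap\{t\in T+I\}$ by the product
$$e^T\Pi\times\{r_Z<\delta e^T\},\qquad\Pi=\{x,\ x/|x|\in B,\ \log|x|\in I\}.$$
Up to a factor independent of the degree, our norm is uniformly equivalent to the $L^2$ norm of the metric $e^{-2T}g$. For this metric the first factor is the fixed set $\Pi$, which is bi-Lipschitz to a cube. The averaged Poincar\'e homotopy of a cube is bounded on $L^2$ \cite{IL}. Applied in the variable $x$, it shows that $\pr^*$ is a homotopy equivalence, with bounds which are uniform in $T$ and local in $z$.

We may thus suppose that $\alpha_T$ is a form on $\{r_Z<\delta e^T\}\subset Z$. If it has degree $p$, its squared norm is comparable to
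$$e^{nT}\sum_me^{2p(T-m)}\|\alpha_T\|^2_{Y_m},$$
where the sets $Y_m$ and the norms are now those of $Z$. As $m\le T$, controlled maps of degree $0$ or $-1$ are bounded for these norms. They lose a bounded number of sites at the outer end, which amounts to decreasing $\delta$. They also preserve the conditions defining $\widetilde L^I_w$, which bear on the sites $m\ge T-l'$ for each fixed $l'$.

By Proposition~\ref{model}(b) for $Z$, we may therefore replace forms by elements of $K_b$ restricted to the sites $m\le N=T-l$, and take the direct limit over $l$. Let $b=[u,v[$ have degree $j$, and let $U,V$ be as in \eqref{riccati}. After division by $e^{(n+2j)T}$, the squared norms of $c$, $\langle x\rangle$ and $a'$ are comparable to
$$\sum_m e^{-2(N-m)}V(m)c_m^2,\qquad E_N(x),\qquad\sum_m e^{2(N-m)}U(m)a_m'^2 .$$

In degree $j-1$ the differential is injective. In degree $j+1$ every element is of the form $d(a,0)$: for $L^I_w$ this is Lemma~\ref{hardy}(b), and for $\widetilde L^I_w$ we take $a_N=0$.

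In degree $j$, we attach to a sequence of closed elements $\langle x^T\rangle$ the real sequence $\lambda_T=x^T_N$. Changing $l$ changes $\lambda$ by an element of $\cO_v$. The sequences $\lambda$ which occur are those of $\cO_u$ in the case of $\widetilde L^I_w$, as one sees by taking $x^T$ constant. In the case of $L^I_w$ they are those of $\cO_{Q_j(u,v)}$, by \eqref{discrete}. If $v=\infty$ the proof is finished. Otherwise the only possible primitive is $c=x^T$, and it satisfies the required bound if and only if $\lambda\in\cO_v$. This is clear for $\widetilde L^I_w$, and for $L^I_w$ it follows from Lemma~\ref{hardy}(a).
\endproof

\subsection{Proof of Proposition~\ref{model}}

\emph{Proof of (a).} We extend $\iota_w$ from $X$ to $X\cup S$. The cases $w=0$ and $w=\infty$ follow from adjunction, so let $w$ be a weight. The sheaves being fine, the cone of $\cA_w\to Ri_*i^{-1}\cA_w$ is the quotient $\mathcal C=i_*i^{-1}\cA_w/\cA_w$. It is supported on $S$.

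A partition of unity in $t$ gives an exact sequence
$$0\to(\cA_w)_y\to L^{]0,2[}_w\to L_w^{]1,2[}\to0,$$
in which the surjection is $(\alpha_T)\mapsto(\alpha_{T+1}-\alpha_T)$. There is a similar sequence for $(i_*i^{-1}\cA_w)_y$ and the complexes $\widetilde L$. Put $G^j=\bigoplus_b\cO_u/\cO_{Q_j(u,v)}$, the sum being over the bars of $Z$ of degree $j$. Passing to quotients and using Lemma~\ref{local}, we obtain an exact sequence
$$G^{j-1}\xrightarrow{\ \Delta\ }G^{j-1}\longrightarrow H^j(\mathcal C_y)\longrightarrow G^j\xrightarrow{\ \Delta\ }G^j .$$

Let $j<A$, and let $Q=Q_j(u,v)$ be such that $u\prec Q$. By Lemma~\ref{Q},
$$\omega(u)\le\omega(Q)\le j<\omega(w^Z).$$
The bounds which define $\cO_u$ and $\cO_Q$ then grow exponentially, or are absent. On both spaces $\Delta$ is onto, and its kernel consists of the constants. So $\Delta$ is bijective on $G^j$. It follows that $H^j(\mathcal C_y)=0$ for $j<A$, and that $H^A(\mathcal C_y)$ injects into $G^A$.

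Along $S$, the complex $\cI_w$ has no cohomology in degrees $>A$. Consider the exact sequence
$$\mathrm{Hom}(\cI_w,\mathcal C[-1])\to\mathrm{Hom}(\cI_w,\cA_w)\to\mathrm{Hom}(\cI_w|_X,\cA_w|_X)\to\mathrm{Hom}(\cI_w,\mathcal C).$$
Its first term is zero, and its last term is $\mathrm{Hom}(H^A(\cI_w),H^A(\mathcal C))$. The extension is therefore unique, over any open set. The same argument applies to morphisms $\cI_w\to\cA_{w'}$ with $w\lesssim w'$, and gives the compatibility in $w$.

For existence, we must check that $H^A(\cI_w)_y\to G^A$ is zero. By uniqueness along the strata already added, $\iota_w$ coincides on $\mathcal N\setminus S$ with the pull-back of $\iota^Z_{w^Z}$. By \eqref{stalk}, the space $H^A(\cI_w)_y$ is spanned by generators of bars with $Q_A(u,v)\lesssim w^Z$. Such a generator is sent to $\pr^*f_b$, that is, to the constant sequence $1$. This sequence lies in $\cO_{Q_A(u,v)}$, which proves (a).

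\medskip
\emph{Proof of (b).} We first choose the forms. If $u\ne0$, let $f_b$ be any representative as in the statement. If moreover $v\ne\infty$, then by (a) we can choose $e_b\in\cA_v(\hM)$ with $de_b=f_b$. If $u=0$ and $v=\infty$, let $f_b$ be any compactly supported representative. If $u=0$ and $v\ne\infty$, we use the exact sequence
$$H^{j-1}(\partial\hM,\cI_v)\to H^j_c(M)\to H^j(\hM,\cI_v)$$
to lift the generator to a class $\varepsilon_b\in H^{j-1}(\partial\hM,\cI_v)$. We represent $\iota_v\varepsilon_b$ by a form $e_b\in\cA_v(\hM)$ which is closed outside a compact set, and put $f_b=de_b$.

By the same long exact sequence, the system $H^*(\partial\hM,\cI_w)$ is the sum of the bars of $M$ with $u\neq0$ and of the bars $[v,\infty[$ generated by the $\varepsilon_b$. The images of their generators by $\iota$ are represented by the $f_b$ and the $e_b$ respectively.

Next we compute the cohomology of the annuli $\{t\in T+I\}$, with bounds. Let $\cL$ be the fine complex of sheaves on $\partial\hM$ made of germs of sequences of forms $\alpha_T$ on these annuli, with $\|\alpha_T\|+\|d\alpha_T\|$ locally bounded. Its stalks are the complexes $L^I_1$. Let $w_1\prec\dots\prec w_s$ be the jumps \eqref{jumps}. Let $\mathcal R$ be the cone, on $\partial\hM$, of the map
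$$\bigoplus_{\nu<s}\cI_{w_\nu}\otimes\cO(w_{\nu+1})\longrightarrow\bigoplus_{\nu\le s}\cI_{w_\nu}\otimes\cO(w_\nu)$$
given by the difference of the maps induced by $\cO(w_{\nu+1})\subset\cO(w_\nu)$ and by $\cI_{w_\nu}\to\cI_{w_{\nu+1}}$. On a single bar $[u,v[$ with $u\ne0$, this map is injective and has cokernel $\cO(u)/\cO(v)$. Direct sums commute with stalks, and with cohomology on a compact space. So the cohomology of $\mathcal R$, at a point or over $\partial\hM$, is obtained from that of the $\cI_w$ by replacing each bar $[u,v[$ by $\cO(u)/\cO(v)$.

Compose $\iota_{w_\nu}$ with the map $\cA_{w_\nu}\otimes\cO(w_\nu)\to\cL$ which sends $\alpha\otimes\lambda$ to $(\lambda_T\alpha)_T$. By (a), these compositions factor through a morphism $\mathcal R\to\cL$. By \eqref{stalk} and Lemma~\ref{local} with $w=1$, it is a quasi-isomorphism on every stalk. Hence it induces an isomorphism on the cohomology of $\partial\hM$.

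Let $D$ be the finite dimensional complex with basis the symbols $e_b,f_b$ and with $de_b=f_b$. Let $C$ be its quotient by the $f_b$ with $u=0$. Write $C_T$ for $C$ with the orthogonal norm given by $|f_b|^2=u(T)$ and $|e_b|^2=v(T)$. For large $T$ our forms define uniformly bounded chain maps
\begin{equation}\label{annulus}
C_T\longrightarrow\Omega(\{t\in T+I\}).
\end{equation}
We have just proved that they induce a quasi-isomorphism on germs of bounded sequences. It follows that, for $T$ large, every closed element of the cone of \eqref{annulus} has a primitive, with a bound independent of $T$. Otherwise a sequence of counterexamples of norm one would be a nonzero class in the complex of bounded sequences. Projecting orthogonally onto the closed elements and taking the primitive of least norm, we get contractions of these cones whose norms are uniformly bounded.

Now take $t_0$ large. The map $D\to\Omega(Y_0)$ is a quasi-isomorphism, because the $f_b$ with $v=\infty$ form a basis of $H^*(M)=H^*(Y_0)$ and $Y_0$ is a bounded smooth domain. So its cone also has a bounded contraction. Consider the \v Cech complex
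$$\check\Omega=\prod_m\Omega(Y_m)\ \oplus\ \prod_m\Omega(Y_m\cap Y_{m+1})[-1].$$
A partition of unity in $t$ has differentials $O(1/r)$, so it gives a controlled homotopy equivalence between $\check\Omega$ and $\Omega_{loc}(M)$. If we replace $\Omega(Y_0)$ by $D$ and all the other factors by $C$, we obtain exactly $\bigoplus_bK_b$, together with a controlled chain map to $\check\Omega$.

The differential of the cone of this map is $d_0+\partial$, where $d_0$ is the sum of the differentials of the local cones and $\partial$ is the \v Cech differential. Let $h$ be the sum of the local contractions. Since $\partial h\partial=0$, the operator $h-h\partial h$ is a contraction of the cone, and it is controlled. Its matrix entries are the required homotopy inverse and homotopies. \qed

\subsection{End of the proof of Theorems~\ref{A} and~\ref{B}}
Parabolicity enters through the next statement.

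\begin{thm}\label{basis}
The classes of the forms $f_b$, where $b=[u,v[$ runs over the bars of $M$ of degree $k$ such that
\begin{equation}\label{cond}
\int^\infty e^{-2kt}u\,dt<\infty\qquad\text{and}\qquad\int^\infty\frac{dt}{e^{-2kt}v}<\infty,
\end{equation}
form a basis of the reduced $L^2$ cohomology of $M$ in degree $k$.
\end{thm}
\proof
Consider the complex of forms such that
$$\sum_me^{-2km}\big(\|\alpha\|^2_{Y_m}+\|d\alpha\|^2_{Y_m}\big)<\infty .$$
Its closed elements of degree $k$ are the closed $L^2$ forms. Its exact ones are the $d\beta\in L^2$ with $\beta/r\in L^2$. Such a form is the $L^2$ limit of $d(\chi(r/R)\beta)$ as $R\to\infty$, for a cut-off function $\chi$ (compare \cite{JZ} and \cite[Lemme 3.1]{C1}). So the reduced cohomology of this complex in degree $k$ is the reduced $L^2$ cohomology.

Controlled maps are bounded for these norms. By Proposition~\ref{model}, it is enough to compute the reduced cohomology in degree $k$ of each $K_b$, with the same weight $e^{-2km}$.

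If $b$ has degree $k+1$, there is no nonzero closed element of degree $k$. If $b$ has degree $k-1$, every finitely supported $a'$ equals $\Delta a$ for a finitely supported $a$, so the exact elements are dense.

Let $b$ have degree $k$, and let $U,V$ be as in \eqref{riccati}. The closed elements are the $\langle x\rangle$ with $E_\infty(x)<\infty$. If $v=\infty$, then $x$ is constant, no nonzero element is exact, and the result is clear. Otherwise the exact elements are those with $\sum V(m)x_m^2<\infty$, and they include the finitely supported ones. Write $x^{[\sigma]}=\max(-\sigma,\min(x,\sigma))$.

Suppose $\sum1/V(m)=\infty$. There are finitely supported sequences $\psi$, with values in $[0,1]$, which tend pointwise to $1$ and satisfy $\sum V(m)(\Delta\psi_m)^2\to0$. It suffices to take $\Delta\psi$ proportional to $1/V$ on long intervals. By dominated convergence, $\psi x^{[\sigma]}\to x^{[\sigma]}$ for the norm $E_\infty^{1/2}$, and $x^{[\sigma]}\to x$ as $\sigma\to\infty$. So the reduced cohomology is zero.

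Suppose $\sum1/V(m)<\infty$. Then $x_\infty=\lim x_m$ is a continuous linear form, and it vanishes on exact elements. If $x_\infty=0$, then $x-x^{[\sigma]}$ has finite support and tends to $x$ as $\sigma\to0$. Finally, an element with $x_\infty\ne0$ exists if and only if $\sum U(m)<\infty$, and in that case $\langle1\rangle$ is one.
\endproof

\emph{Proof of Theorem~\ref{A}.} Each of the two conditions of the theorem is preserved when the weight decreases, and there are finitely many jumps. If $w_\pm$ dominates all the jumps which satisfy the corresponding condition, and $w_+\gtrsim e^{2kt}$, then $w_-\lesssim w_+$ and \eqref{cond} is equivalent to $u\lesssim w_-$ and $w_+\prec v$. The bars with this property span the image in Theorem~\ref{A}. \qed

\medskip
\emph{Proof of the formula in Theorem~\ref{B}.} Let $\ell(S)\le2$ be the greatest number of terms in a chain of odd dimensional strata whose closures contain $S$. Put
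$$\Lambda_0=\emptyset,\qquad\Lambda_1=\{1\},\qquad\Lambda_2=\{1/t,\,1,\,t\}.$$
We claim that every jump \eqref{jumps} along $S$ with $\omega\in\Z$ is equivalent to $e^{2\omega t}\lambda$ for some $\lambda\in\Lambda_{\ell(S)}$.

We argue by decreasing induction on $\dim S$. Let $[u,v[$ be a bar of $Z$ of degree $j$. Unless they are $0$ or $\infty$, the weights $e^{n_St}u$ and $e^{n_St}v$ are jumps along higher strata. By Lemma~\ref{Q}, a new jump occurs only if $\omega(u)\le j\le\omega(v)$, and its exponent is $j+n_S/2$. This is an integer only if $\dim S$ is odd. In that case the higher strata have $\ell\le\ell(S)-1\le1$. Since $u\prec v$, there are three possibilities, and the last two require $\ell(S)=2$.
\begin{itemize}
\item $U$ and $1/V$ decay exponentially. Then $q\asymp1$ by \eqref{bounds}.
\item $U\asymp1$ and $1/V$ decays exponentially. Then $q(T)\lesssim T$ by \eqref{bounds}. By the Cauchy--Schwarz inequality, the minimizer in \eqref{var} is then at least $1/2$ on $[T/2,T]$ for $T$ large. So $q\asymp t$.
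\item $V\asymp1$ and $U$ decays exponentially. Then \eqref{bounds}, and the test function which rises linearly from $0$ to $1$ on $[T/2,T]$, give $q\asymp1/t$.
\end{itemize}
This proves the claim. Every $\lambda\in\Lambda_2$ satisfies $\int^\infty\lambda\,dt=\int^\infty dt/\lambda=\infty$. So \eqref{cond} reduces to $\omega(u)<k<\omega(v)$, and we conclude by \eqref{IH}. \qed

\medskip
\emph{The example in Theorem~\ref{B}.} In general, the image of $IH^k_{p_-}$ in $IH^k_{p_+}$ is spanned by the bars with $\omega(u)<k<\omega(v)$, and all of these satisfy \eqref{cond}. We need a manifold with one more bar satisfying \eqref{cond}.

Let $\Sigma=\R\times\mathbb S^1$ carry the catenoid metric $\cosh^2s\,(ds^2+d\theta^2)$. The product $X=\R^2\times\Sigma\times\Sigma$ has three factors with conical ends, so it is QFB of depth three up to quasi-isometry \cite{KR3}. Use polar coordinates $(e^\tau,\vartheta)$ on $\R^2$. Let $\psi$ be a smooth function, equal to $0$ on $]-\infty,-\frac12]$ and to $1$ on $[\frac12,\infty[$. Put
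$$\eta=d\theta_1\wedge d\theta_2,\qquad\gamma=d\vartheta\wedge d\big(\psi(s_1/\tau)\big)\wedge d\big(\psi(s_2/\tau)\big)\quad(\tau>1).$$
Extended by zero, $\gamma$ is smooth and closed outside the compact set $\{\tau\le2,\ |s_1|\le1,\ |s_2|\le1\}$. On its support we have $|s_i|\le\tau/2$ and $|d(\psi(s_i/\tau))|\lesssim(\tau\cosh s_i)^{-1}$. Hence
$$\int|\gamma|^2\lesssim\int^\infty\frac{d\tau}{\tau^2}<\infty .$$
Moreover $\|\eta\|^2_{\{m<t<m+2\}}=O(m^2e^{6m})$. If $X_0$ is a large compact smooth domain, then $\int_{\partial X_0}\eta\wedge\gamma=\pm(2\pi)^3$.

Let $M$ be the double of $\overline{X\setminus X_0}$, with a metric equal to that of $X$ near infinity on both ends. Pull $\eta$ and $\gamma$ back by a smooth folding map. Let $\chi$ be a smooth function equal to $0$ on one end and to $1$ on the other. The form $\alpha=d(\chi\eta)$ has compact support and $\int_M\alpha\wedge\gamma\ne0$. So its reduced $L^2$ class is not zero.

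Write $[\alpha]=\sum\mu_b[f_b]$ in $H^3_c(M)$, the sum being over the bars with $u=0$. By the proof of Theorem~\ref{basis}, some bar $b=[0,v[$ with $\mu_b\ne0$ satisfies \eqref{cond}. On the other hand, $\alpha$ is exact in $\cA_w(\hM)$ for $w=t^2e^{6t}$. By Proposition~\ref{model}(b), the element $\langle1\rangle\in K_b$ has a primitive whose squared norm at the site $m$ is $O(w(m))$. This means $v\lesssim t^2e^{6t}$. Thus $\omega(v)\le3$, and $b$ is the required bar. \qed

\subsection{Applications}
In depth one the fibers are closed manifolds, all their bars are $[0,\infty[$, and $Q_j(0,\infty)=e^{2jt}$. We recover in this way:
\begin{itemize}
\item the theorem of \cite{HHM} for fibered boundary metrics;
\item the formula $\cH^k(M)\simeq\ima[H^k_c(M)\to H^k(M)]$ when the base is a point \cite{APS} or a circle \cite{HHM,C1}.
\end{itemize}
We turn to QALE spaces, whose depth is arbitrary.

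\medskip
\emph{Proof of Corollary~\ref{Cq}.} A QALE metric is QFB up to quasi-isometry \cite{DM,CDR}. The map $\pi$ extends to a map $\hat\pi$ from $\hM$ to the radial compactification $\widehat X$ of $X=\C^n/\Gamma$. This map identifies $\partial\hM$ with $\mathbb S^{2n-1}/\Gamma$, stratified by isotropy type. Let $H$ be an isotropy group, with fixed subspace $W$. Along the points of $W$ with isotropy $H$, the resolution pulls back to the product of $W$ with a crepant resolution $Z$ of $W^\perp/H$ \cite[Chapter 9]{J}. For the corresponding stratum $S$ at infinity, the fiber is $Z$ and $n_S=\dim_\R W$.

We use two facts. First, $R^j\pi_*\R=0$ for $j$ odd, because crepant resolutions of quotient singularities have no odd cohomology \cite{Ba}. Second, by the decomposition theorem \cite{BBD}, $R\pi_*\R$ is a sum of shifted intersection complexes of local systems on the strata of $X$. By the product structure, these local systems become constant on the subspaces $W$. Therefore
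$$R^j\pi_*\R=\bigoplus_\alpha\cS_\alpha,$$
where $\cS_\alpha$ is a direct summand of the direct image of a constant sheaf by a finite map $W_\alpha\to X$. Put $d_\alpha=\dim_\R W_\alpha$, which is even. Every nonzero local section of $\cS_\alpha$ has support of dimension $d_\alpha$. The cohomology of $\cS_\alpha$ lies in degree $0$, and its cohomology with compact support lies in degree $d_\alpha$. In particular $H^j(M)=H^0(X,R^j\pi_*\R)$, so that each class of $H^j(M)$ has a support in $X$.

We prove the following two statements by induction on $n$.
\begin{itemize}
\item The bars $[u,v[$ of degree $j$ with $v\ne\infty$ satisfy $\omega(v)<j$.
\item The image of $H^j(\hM,\cI_w)$ in $H^j(M)$ consists of $0$ and of the classes whose support has dimension $d$, with $d=0$ or $e^{(2j+d)t}\lesssim w$.
\end{itemize}
They are clear for $n=0$. Assume them for the fibers $Z$, and apply Lemma~\ref{Q} and \eqref{stalk}. The bars of $Z$ with $v\neq\infty$ disappear, and the others become $[e^{(2j+d)t},\infty[$, also when $d=0$. So $H^j(\cI_w)_y$ is the subspace of $H^j(Z)$ spanned by the classes whose support has dimension $d$ with $e^{(2j+d+n_S)t}\lesssim w$. Here $d+n_S$ is the dimension of the corresponding support in $X$ near $y$.

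Let $\kappa:X\to\widehat X$ be the inclusion. It follows that the $j$-th cohomology sheaf of $R\hat\pi_*\cI_w$ is
$$\bigoplus_{e^{(2j+d_\alpha)t}\lesssim w}\kappa_*\cS_\alpha\ \oplus\bigoplus_{w\prec e^{(2j+d_\alpha)t}}\kappa_!\cS_\alpha .$$
The hypercohomology spectral sequence is concentrated in even degrees, so it degenerates. Its term $E_2^{0,j}$ injects into $H^j(M)$, which gives the second statement. The other terms of total degree $j$ are the $E_2^{d,j-d}$ with $d\ge2$, and they vanish for $w\gtrsim e^{(2j-d)t}$. This gives the first statement.

Consequently the only bars of degree $k$ which satisfy \eqref{cond} are the bars $[0,\infty[$. They span the classes supported at the origin, and Theorem~\ref{basis} completes the proof. \qed

\end{document}
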